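# Jung's theorem in dimension three: the automorphisms of SL₂/Γ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ ⊂ SL₂ be a finite non-cyclic subgroup. The automorphism group of the smooth affine threefold SL₂/Γ acts infinitely transitively. We determine this group: it is an amalgamated product of a linear and a triangular group, as in the Jung–van der Kulk theorem for the plane. We also classify all actions of the additive group. It follows that all reductive group actions are linearizable, that the Tits alternative holds, and that embeddings of the affine line have continuous moduli.

## 1. Introduction

The ground field k is algebraically closed of characteristic zero.

### Previous results

A smooth affine variety X is *flexible* if the group SAut(X) generated by its 𝔾ₐ-actions is transitive. In dimension at least two, this group is then m-transitive for every m [AFKKZ].

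In dimension two, the automorphism groups of many such varieties are known. Jung and van der Kulk showed that Aut(𝔸²) is the amalgamated product of the affine and triangular groups [Ju, vdK]. Rentschler classified the 𝔾ₐ-actions on 𝔸² [Re]. Danilov and Gizatullin [DG], and later others, extended this picture to many surfaces; see [KPZ].

In dimension three, the structure theory concerns *tame* subgroups. These are proper subgroups for 𝔸³ [SU], for the quadric cone [AG10], and for SL₂ [LV]. For the tame group of SL₂, Bisi, Furter and Lamy proved the Tits alternative and the linearizability of finite subgroups [BFL].

Full automorphism groups have been computed for various varieties whose 𝔾ₐ-actions have a common non-constant invariant; see [DMP, AG17], and [Ra] for recent work. To my knowledge, no explicit generating set was known for the automorphism group of any flexible variety of dimension at least three.

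Natural test cases are the normal affine threefolds with an open SL₂-orbit. By Popov's classification [Po], they are the homogeneous spaces SL₂/Γ, with Γ finite, and certain embeddings of SL₂/Γ with Γ cyclic. Gaifullin [Ga] determined which are toric, as a first step towards describing their automorphism groups. We describe the group whenever Γ is not cyclic. The cyclic case, which includes Gaifullin's embeddings, is not settled here.

### Results

Throughout, Γ ⊂ SL₂ is a finite non-cyclic subgroup acting by right multiplication, and X = SL₂/Γ. Thus Γ is binary dihedral, tetrahedral, octahedral or icosahedral. It contains −1 and has no fixed point on ℙ¹.

Examples of X are the complement in ℙ³ of the tangent surface of a twisted cubic (|Γ| = 12), and the open orbits in the Fano threefold V₅ and in the Mukai–Umemura threefold [MU].

Write a point of SL₂ as a pair of rows (r,s), with r = (a,b) and s = (c,d). Put

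$$A=k[a,b,c,d]/(ad-bc-1),\qquad S=k[a,b]^\Gamma,\qquad \partial=a\,\partial_c+b\,\partial_d .$$

For q ∈ S, the *shear*

$$E_q(r,s)=(r,\ s+q(r)\,r)$$

commutes with Γ, so it descends to X. The action t ↦ E_{tq} is the flow of q∂.

Let N be the normalizer of Γ in SL₂, and let W = N/Γ. Then W = S₃ for the quaternion group, W = ℤ/2 for the other binary dihedral groups and the binary tetrahedral group, and W = 1 otherwise. Let T ⊂ B ⊂ PGL₂ be the diagonal and lower triangular subgroups. Left multiplication by SL₂, right multiplication by N, and the shears give two subgroups of Aut(X):

$$L=\mathrm{PGL}_2\times W,\qquad J=\{E_q: q\in S\}\rtimes(T\times W).$$

**Theorem A.** *We have L ∩ J = B × W, and*

$$\operatorname{Aut}(X)=L *_{B\times W} J .$$

**Theorem B.** *Every 𝔾ₐ-action on X is conjugate to t ↦ E_{tq} for some q ∈ S. The conjugating automorphism can be taken to be a product of shears and left multiplications.*

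**Corollary C.**

1. *Aut(X) = SAut(X) ⋊ W.*
2. *Every algebraic subgroup of Aut(X) is conjugate into L or J. Every reductive subgroup, in particular every finite subgroup, is conjugate into L.*
3. *Every subgroup of Aut(X) is virtually solvable or contains a non-abelian free group.*

**Corollary D.** *The fibres of X → (𝔸² ∖ 0)/Γ, (r,s) ↦ r, are closed affine lines. The fibres over r and r′ are equivalent under Aut(X) if and only if r and r′ have the same image in ℙ¹/N. In particular, X contains a one-parameter family of pairwise inequivalent lines.*

By contrast, all closed embeddings of 𝔸¹ into a connected complex linear algebraic group without characters, of dimension at least four, are equivalent [FvS].

### Method

We follow Rentschler's strategy of shrinking the Newton polygon of an invariant. We also use Makar-Limanov's technique of passing to an associated graded ring (see [Fr]). Here that ring defines the cone ad = bc, as in [LV].

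Two new arguments make the strategy work in dimension three. First, every homogeneous Γ-equivariant 𝔾ₐ-action on the cone preserves the row space of a matrix (Proposition 2). This reduces the study of leading forms to a plane over the field k(ℙ¹). Second, the resulting change of coordinates has at most one pole on ℙ¹, and so, being Γ-invariant, it has none (Lemma 4).

## 2. Preliminaries

We write LND for locally nilpotent derivation. On an affine variety, LNDs correspond to 𝔾ₐ-actions. The kernel of a non-zero LND has transcendence degree one less than the dimension [Fr]. We use the following form of Rentschler's theorem [Re]:

> If K is a field of characteristic zero, the kernel of a non-zero K-linear LND of K[b,d] is K[h], where h is a member of a coordinate system.

### Lifting

The map SL₂ → X is a Galois étale cover, and both SL₂ and 𝔸¹ × SL₂ are simply connected. Hence every automorphism of X lifts to an automorphism of SL₂ normalizing Γ. Likewise every 𝔾ₐ-action lifts uniquely, and the lift commutes with Γ.

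### Two-dimensional modules

Since Γ has no fixed point on ℙ¹, the Γ-modules ⟨a,b⟩ and ⟨c,d⟩ are irreducible.

**Lemma 1.** *Let Λ be a k-domain with a Γ-action, and let δ be an LND of Λ commuting with Γ. Let V = ⟨α,β⟩ ⊂ Λ be an irreducible two-dimensional Γ-module with δV ≠ 0. Let e ≥ 1 be maximal with δᵉV ≠ 0. Then:*

1. *F = δᵉα and G = δᵉβ lie in ker δ and span a Γ-module isomorphic to V;*
2. *δ(f(α,β)) ≠ 0 for every non-constant polynomial f over k.*

*Proof.* The map δᵉ is equivariant and non-zero on V, hence injective on V. This proves (1).

Let f have degree n ≥ 1 and top form fₙ. The coefficient of t^{ne} in exp(tδ)f(α,β) is fₙ(F,G)/(e!)ⁿ. It is non-zero, because fₙ is a product of linear forms and F, G are linearly independent. This proves (2). ∎

### Leading forms

The ring

$$R=k[a,b,c,d]/(ad-bc)$$

is a domain. It is bigraded, with a, b of bidegree (1,0) and c, d of bidegree (0,1). We identify it with a subring of k[x,y,u,v] by

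$$a=xu,\qquad b=xv,\qquad c=yu,\qquad d=yv .$$

Then Γ acts only on u and v, and

$$R_{i,j}=x^iy^j\,k[u,v]_{i+j}. \tag{1}$$

The monomials not divisible by ad form a basis of both A and R. For 0 ≠ f ∈ A, let Supp f ⊂ ℕ² be the set of bidegrees occurring in its expansion in this basis.

A *weight* is a pair w = (m,n) of coprime positive integers. Let deg_w f be the maximum of mi + nj on Supp f. Let f^w ∈ R be the sum of the terms attaining this maximum.

The rewriting rule ad → bc + 1 increases neither partial degree. So the elements with deg_w ≤ l, together with 0, are exactly those represented by polynomials of weighted degree at most l. They form a Γ-stable filtration of A whose associated graded Γ-algebra is R.

Let δ be a non-zero LND of A commuting with Γ. Let ε be the maximum of deg_w δg − deg_w g over g ∈ {a,b,c,d}. Then δ raises degrees by at most ε, and induces a non-zero derivation δ^w of R, homogeneous of w-degree ε. This derivation is locally nilpotent and commutes with Γ, and

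$$\delta f=0\ \Longrightarrow\ \delta^w f^w=0. \tag{2}$$

## 3. Equivariant additive actions on the cone

Put z = a/b = c/d = u/v ∈ Frac R.

**Proposition 2.** *Let w = (m,n) be a weight, and let D be a w-homogeneous LND of R commuting with Γ. Then Dz = 0.*

*Proof.* Let Q = Spec R ∖ {0} be the variety of matrices of rank one. It is the smooth locus of Spec R, so the 𝔾ₐ-action of D preserves it. This action is normalized by the 𝔾ₘ-action λ·(r,s) = (λᵐr, λⁿs). The function z defines a morphism Q → ℙ¹, sending a matrix to its row space.

*Step 1: the quotient surface.* Over the two standard charts of ℙ¹, the variety Q is 𝔸¹ × (𝔸² ∖ 0), with coordinates (z; b,d) and (z⁻¹; a,c). The maps

$$(z,\,(b^n:d^m))\qquad\text{and}\qquad(z^{-1},\,(a^n:c^m))$$

glue to a flat surjective morphism π: Q → Σ. Here Σ is the ℙ¹-bundle over ℙ¹ with transition aⁿ/cᵐ = z^{n−m}bⁿ/dᵐ, that is, the Hirzebruch surface 𝔽_{|m−n|}. Since m and n are coprime, the fibres of π are exactly the 𝔾ₘ-orbits.

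*Step 2: the limiting row space.* Suppose Dz ≠ 0. Then D⟨a,b⟩ ≠ 0, and Lemma 1 gives F = Dᵉa and G = Dᵉb. They are linearly independent and homogeneous of the same w-degree. Hence ρ = F/G is a non-constant rational function on Σ.

Let U be the set of ξ ∈ Q such that G(ξ) ≠ 0 and z is non-constant on 𝔾ₐ·ξ. It is non-empty, open, and stable under both 𝔾ₐ and 𝔾ₘ. So π(U) is open and U = π⁻¹(π(U)). The function ρ is regular on π(U), because its pullback is regular on U.

For ξ ∈ U, the polynomials a(t·ξ) and b(t·ξ) have degree at most e in t. Their coefficients of tᵉ are F(ξ)/e! and G(ξ)/e!. Therefore

$$\lim_{t\to\infty} z(t\cdot\xi)=\rho(\pi(\xi)).$$

Extend t ↦ π(t·ξ) to a morphism ℙ¹ → Σ. Its image is an irreducible curve

$$C_\xi=\pi(\mathbb G_a\cdot\xi)\cup\{\infty_\xi\}$$

that dominates the base ℙ¹. The function ρ is constant on π(𝔾ₐ·ξ), and the point ∞_ξ lies over the point z = ρ(π(ξ)) of the base.

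*Step 3: ρ has no indeterminacy point.* Suppose that p ∈ Σ is one. For λ ∈ k, let Z_λ be the support of the divisor of zeros of ρ − λ. Every Z_λ contains p, and distinct Z_λ have no common component. We can therefore choose λ so that p does not lie over z = λ and every component of Z_λ meets π(U).

Let C be a component of Z_λ through p. Choose ξ ∈ U such that π(ξ) lies on C and on no other component of Z_λ. Then C_ξ ⊂ Z_λ, so C_ξ = C.

The point ∞_ξ lies over z = λ, so it differs from p. Hence p ∈ π(𝔾ₐ·ξ) ⊂ π(U). But ρ is regular there, a contradiction.

*Step 4: conclusion.* We now have a non-constant morphism ρ: Σ → ℙ¹. The class of its fibre is nef and has square zero.

The nef cone of Σ is spanned by the class Φ of the ruling and a section class H, with H² = |m−n| and H·Φ = 1. Write the fibre class of ρ as iH + jΦ with i, j ≥ 0. Since ρ contracts the curves C_ξ, which dominate the base, we have i > 0. The equation

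$$i^2|m-n|+2ij=0$$

then gives m = n = 1 and j = 0.

Thus Σ = ℙ¹ × ℙ¹, and ρ factors through the second projection. In other words, F/G ∈ k(b/d). The function b/d = a/c is the ratio of the two rows, so it is Γ-invariant. But F/G is not Γ-invariant, since ⟨F,G⟩ is irreducible. This contradiction proves Dz = 0. ∎

Put K = k(z). The subring K·R of Frac R is the polynomial ring K[b,d], and R_{i,j} ⊂ K bⁱdʲ.

**Corollary 3.** *Let δ ≠ 0 be an LND of A commuting with Γ, and let f ∈ ker δ be non-constant. For every weight w = (m,n), we have f^w = θhˡ with θ ∈ K\*, l ≥ 1, and*

$$h=d-\eta\, b^{n/m}\qquad\text{or}\qquad h=b-\eta\, d^{m/n}.$$

*Here η ∈ K, and η = 0 unless the exponent is an integer.*

*Proof.* By Proposition 2, δ^w extends to a non-zero homogeneous K-linear LND of K[b,d]. By Rentschler's theorem its kernel is K[h] for a coordinate h, which we take without constant term.

The kernel is graded, and its non-constant elements have w-degree at least that of h. So h is homogeneous. A coordinate has a non-zero linear part. Hence, up to a factor in K\*, h has one of the two stated forms. By (2), f^w is a homogeneous element of K[h]. ∎

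## 4. Proof of Theorem B

Let 𝒯 ⊂ Aut(SL₂) be the group generated by left multiplications and shears. It commutes with Γ.

For f ∈ A ∖ {0}, let μ₁(f) and μ₂(f) be the largest first and second coordinates of points of Supp f. Equivalently, they are the least degree in a, b, and the least degree in c, d, of a polynomial representing f. So the element (r,s) ↦ (s,−r) of 𝒯 interchanges μ₁ and μ₂.

**Lemma 4.** *Let δ ≠ 0 be an LND of A commuting with Γ. Let f ∈ A^Γ ∩ ker δ satisfy μ₁(f) ≥ μ₂(f) > 0. Then there is q ∈ S with*

$$\mu_1(E_q^*f)<\mu_1(f),\qquad \mu_2(E_q^*f)=\mu_2(f).$$

*Proof.* Write μᵢ = μᵢ(f).

*The Newton polygon.* Suppose that a weight w attains its maximum on Supp f at a single point (i,j). Then f^w ∈ K bⁱdʲ, so Corollary 3 gives i = 0 or j = 0. Taking w = (m,1) and w = (1,m) with m large shows that (μ₁,0) and (0,μ₂) lie in Supp f.

Now take the weight w = (m,n) with mμ₁ = nμ₂, so that n ≥ m. Consider the face of the convex hull of Supp f on which w is maximal. Each endpoint of this face is the unique maximum for a weight of nearby slope, and so lies on an axis. Hence deg_w f = mμ₁, and both b^{μ₁} and d^{μ₂} occur in f^w ∈ K[b,d].

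By Corollary 3, we have m = 1 and

$$f^w=\theta\,(d-\eta b^n)^l,\qquad l=\mu_2,\quad nl=\mu_1,\quad \theta,\eta\in K^*.$$

*Absence of poles.* In the variables x, y, u, v this reads

$$f^w=P\,(y-q\,x^n)^l,\qquad P=\theta v^l,\quad q=\eta v^{n-1}.$$

Here P and q are homogeneous rational functions of u, v, of degrees l and n − 1.

Since f^w ∈ R^Γ, equation (1) shows that P, Pq and Pqˡ are Γ-invariant polynomials. In particular q is Γ-invariant. Write q = q₁/q₀ with coprime forms q₀ and q₁. Then q₀ˡ divides P, which has degree l. So deg q₀ ≤ 1.

If q₀ were linear, its zero would be a Γ-fixed point of ℙ¹. Hence q₀ is constant, and q is an invariant form of degree n − 1. We regard it as an element of S.

*The reduction.* Both E_q^* and its inverse preserve the w-filtration. The induced automorphism of R is y ↦ y + qxⁿ. Thus (E_q^*f)^w = Pyˡ.

Consequently Supp(E_q^*f) contains (0,l), and all its other points satisfy i + nj < nl. This gives both assertions. ∎

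*Proof of Theorem B.* Lift a non-trivial action on X to an LND δ of A commuting with Γ. Choose a non-constant f ∈ A^Γ ∩ ker δ.

For ψ ∈ 𝒯, we may replace the pair (δ,f) by (ψ^*δ(ψ^*)⁻¹, ψ^*f). Do this so that μ₁(f) + μ₂(f) is minimal and μ₁(f) ≥ μ₂(f). Lemma 4 forces μ₂(f) = 0, that is, f ∈ k[a,b]. Lemma 1(2) then gives δa = δb = 0.

Differentiating ad − bc = 1 gives a·δd = b·δc. Therefore δ = q∂, where q = d·δc − c·δd.

On A[a⁻¹] = k[a^{±1},b][c] we have δ = qa·∂_c, so local nilpotence forces q ∈ k[a^{±1},b]. In the same way q ∈ k[a,b^{±1}]. Hence q ∈ k[a,b]. Finally q is Γ-invariant, because δ and ∂ both commute with Γ. ∎

The same two localizations show that ker ∂ = k[a,b].

## 5. Proof of Theorem A

### Generation

Let φ be an automorphism of SL₂ normalizing Γ. The LND φ^*∂(φ^*)⁻¹ commutes with Γ. By the proof of Theorem B, after composing φ with an element of 𝒯 we may assume that this LND is q∂ with q ≠ 0.

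Taking kernels gives φ^*k[a,b] = k[a,b]. So φ induces an automorphism α of the plane of first rows, and α normalizes Γ.

We claim that α is linear. It fixes the origin, which is the only Γ-fixed point. Suppose it has degree n ≥ 2. Its Jacobian is constant, so the degree n parts of its two components have Jacobian zero. Being forms of the same degree, they are then linearly dependent. On the other hand, the components span an irreducible Γ-module. Projection to degree n is equivariant and non-zero on this module, hence injective. This contradiction proves the claim.

Thus α(r) = λrν with λ ∈ k\* and ν ∈ N. The map (r,s) ↦ (λrν, λ⁻¹sν) induces an element of L. Composing with its inverse, we may assume α = id. Then φ commutes with Γ, because Γ acts faithfully on first rows. The determinant condition gives

$$\varphi(r,s)=(r,\ s+h\,r)\qquad\text{with } h\in A^\Gamma .$$

The map φ restricts to an automorphism of each line {(r, s+tr) : t ∈ k}. Its derivative along these lines is 1 + ∂h, which therefore vanishes nowhere. The units of A are constant, so ∂h is constant.

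Under left multiplication by SL₂, we have A = k ⊕ A′, where A′ is the sum of the non-trivial irreducible submodules. Since ∂ comes from the Lie algebra of this action, ∂A ⊂ A′. Hence ∂h = 0, so h ∈ S and φ = E_h.

This proves that L and J generate Aut(X).

### Relations

Let deg denote deg_{(1,1)}. For φ ∈ Aut(X), let e₁(φ) and e₂(φ) be the degrees of the two rows of a lift of φ. They do not depend on the lift. Put deg φ = max(e₁(φ), e₂(φ)).

The entries of each row span an irreducible Γ-module. This module injects into the graded piece of R in its top degree, so the two entries have linearly independent leading forms. As binary forms split into linear factors, every non-zero polynomial q in two variables satisfies

$$\deg \varphi^*q(a,b)=e_1(\varphi)\deg q,\qquad \deg\varphi^*q(c,d)=e_2(\varphi)\deg q. \tag{3}$$

An element j ∈ J lifts to a map

$$(r,s)\mapsto\big(\lambda r\nu,\ (\lambda^{-1}s+q(r)r)\nu\big).$$

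If q is constant, then j ∈ B × W. Otherwise deg j = 1 + deg q > 1. Hence L ∩ J = B × W.

Composition with an element of L preserves the degree. We also have the following two rules.

- If e₁(φ) ≥ e₂(φ) and j ∈ J ∖ L, then (3) gives e₁(jφ) < e₂(jφ) = deg j · deg φ.
- If e₁(φ) < e₂(φ) and ℓ ∈ L ∖ J, then e₁(ℓφ) = deg φ ≥ e₂(ℓφ). Indeed, the matrix by which ℓ multiplies on the left has non-zero upper right entry.

Let j₁, …, j_p ∈ J ∖ L, let ℓ₁, …, ℓ_{p−1} ∈ L ∖ J, and let ℓ₀, ℓ_p ∈ L. By induction,

$$\deg(\ell_p\,j_p\,\ell_{p-1}\cdots \ell_1\,j_1\,\ell_0)=\prod_{i=1}^p\deg j_i. \tag{4}$$

For p ≥ 1 this exceeds 1. So no non-empty reduced word is the identity, and Theorem A follows. ∎

## 6. Proofs of the corollaries

*Proof of Corollary C.*

(1) The projections of L and J onto W agree on B × W. They therefore define a split surjection Aut(X) → W. Its kernel is generated by PGL₂ and the shears, since W normalizes the group that these generate. This group is generated by 𝔾ₐ-subgroups, and it contains every 𝔾ₐ-subgroup by Theorem B. So it equals SAut(X).

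(2) Let H be an algebraic subgroup, and choose a non-constant q ∈ S. The H-translates of q(a,b) and q(c,d) span a finite-dimensional space. By (3), the elements of H have bounded degree. By (4), they have bounded length in the amalgam. A subgroup of bounded length in an amalgam is conjugate into a factor [Se, I.4.3].

Suppose now that H is reductive and contained in J. For some n, it lies in the algebraic group

$$J_n=\{E_q:\deg q\le n\}\rtimes(T\times W).$$

It is an algebraic subgroup of Jₙ, as one sees by letting both groups act on a finite-dimensional Jₙ-stable subspace generating k[X]. In characteristic zero, every reductive subgroup of a linear algebraic group is conjugate into any given Levi subgroup [Mo]. So H is conjugate into T × W ⊂ L.

(3) Let H contain no non-abelian free group. Then, acting on the Bass–Serre tree of the amalgam, H fixes a vertex, fixes an end, or preserves a pair of ends [PV].

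In the first case H is conjugate into L or J. The group J is solvable, and the linear group L satisfies the Tits alternative [Ti].

In the other cases, a subgroup H′ of index at most two fixes an end. Translation towards this end defines a homomorphism H′ → ℤ. Its kernel is an increasing union of groups, each of which fixes an edge. Edge stabilizers are conjugate to the metabelian group B × W. So the kernel is metabelian, and H is solvable. ∎

*Proof of Corollary D.* The group Γ acts freely on 𝔸² ∖ 0. So the fibres in question are isomorphic images of the lines t ↦ (r, s+tr).

A non-constant morphism γ: 𝔸¹ → X lifts to a matrix (r(t), s(t)) ∈ SL₂(k[t]). The degrees of its rows have positive sum, while its determinant is 1. Hence the leading coefficient vectors of r(t) and s(t) are proportional. Their common direction defines a point

$$\operatorname{dir}(\gamma)\in\mathbb P^1/N,$$

which is independent of the lift and of affine reparametrization.

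This point can be read from either row. Shears keep one row fixed, and so do the elementary matrices generating SL₂. Right multiplication by N does not change the class in ℙ¹/N. By Theorem A, dir is therefore invariant under Aut(X).

The fibre over r has direction [r], which proves necessity. Conversely, if r′ = λrν with λ ∈ k\* and ν ∈ N, then an element of T × W carries one fibre to the other. ∎

**Remark.** The hypothesis on Γ is needed. By Corollary C(2), unipotent algebraic groups act on X with orbits of dimension at most one. If instead Γ is the diagonal cyclic group of order n, the LNDs ∂ and a^{2n−2}(a∂_b + c∂_d) commute with Γ and with each other. They define a 𝔾ₐ²-action on SL₂/Γ with two-dimensional general orbits.
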